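\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{RHP}[theorem]{RH Problem}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\T}[1]{\mathcal T_{\mathrm{#1}}}

\begin{document}
\title[Toda lattice with a background of infinite genus]{Long-time asymptotics of the Toda lattice with an almost periodic background of infinite genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long-time behavior of the Toda lattice on a reflectionless almost periodic background with homogeneous spectrum. The spectrum may be a Cantor set, as it is for the subcritical almost Mathieu operator. The position of one saddle point relative to the spectrum divides the $(n,t)$-half plane into infinitely many regions. For all data in the Szeg\H{o} class we find the leading term on the whole lattice. It is an explicitly modulated almost periodic solution, which may carry infinitely many solitons. For finitely supported perturbations, the convergence is exponential while the saddle point is off the spectrum. When the saddle point collides with a generic gap edge of Akhiezer--Levin type, the correction has order $t^{-1/3}$ and is given by a Painlev\'e XXXIV transcendent.
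\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the behavior as $t\to+\infty$ of the Toda lattice
\begin{equation}\label{toda}
\ddot x_n=e^{x_{n-1}-x_n}-e^{x_n-x_{n+1}},\qquad n\in\mathbb Z,
\end{equation}
with an almost periodic background. Its Lax operator is the Jacobi matrix
\[
(J(t)u)_n=a_nu_{n+1}+b_nu_n+a_{n-1}u_{n-1},\qquad
a_n=\tfrac12e^{(x_n-x_{n+1})/2},\quad b_n=-\tfrac12\dot x_n .
\]
If $J=J(0)$ is bounded, the solution is global and all $J(t)$ are unitarily equivalent \cite[Ch.~12]{Te}.

Fix a compact set $E\subset\mathbb R$ of positive length which is \emph{homogeneous}: for some $\eta>0$,
\[
|E\cap(\lambda-d,\lambda+d)|\ge\eta d,\qquad \lambda\in E,\quad 0<d\le\operatorname{diam}E .
\]
The backgrounds are the Jacobi matrices with spectrum $E$ that are reflectionless, meaning that the diagonal entries of the resolvent are purely imaginary a.e.\ on $E$. Sodin and Yuditskii \cite{SY} showed that they are almost periodic and form a torus $\{J(\alpha)\}$, with one circle for each bounded gap of $E$. The Toda flow is linear on this torus \cite{ViY,BDLV}. The class contains all periodic and algebro-geometric solutions. It also contains the subcritical almost Mathieu operators with Diophantine frequency, whose spectra are homogeneous Cantor sets \cite{LYZZ}.

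For a constant background, the long-time asymptotics of \eqref{toda} were established in \cite{Ka,KrT1} by the steepest descent method of Deift and Zhou \cite{DZ}. Kamvissis and Teschl \cite{KT} treated backgrounds of finite genus. They found that the perturbed lattice approaches a modulated lattice rather than the original one. Their theorem needs a moment condition on the perturbation and omits the directions attached to resonant band edges, where they predicted a Painlev\'e region. Solitons were added in \cite{KrT2}, and the KdV equation was treated in \cite{MT}. More recently, Painlev\'e XXXIV transitions on finite-genus backgrounds were found by Fan, Li, Yang and Zhang \cite{FLYZ} for the defocusing NLS equation and by Fan, Li and Yang \cite{FLY} for the defocusing mKdV equation; see \cite{MF} for a focusing case.

All these works use a compact Riemann surface. The importance of problems on quasi-periodic backgrounds is noted by Deift \cite[Problem 1]{De}, and a stationary scattering theory for homogeneous sets was built in \cite{VoY,PY}. As far as we know, however, no long-time asymptotic formula has been available for perturbations of a background with Cantor spectrum. We obtain such formulas here.

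Let $G(z,\lambda)$ and $\omega_z$ be the Green function and the harmonic measure of $\Omega=\overline{\mathbb C}\setminus E$, and put
\begin{equation}\label{Phi}
G(z)=G(z,\infty),\quad P(z)=\Re z-\int\lambda\,d\omega_z(\lambda),\quad \Phi(z;\xi)=P(z)+\xi G(z).
\end{equation}
Lemma~\ref{phase} shows that near the real axis $\Phi(\cdot;\xi)$ changes sign at exactly one point $z_0(\xi)$, which we call the saddle point. For real $x\notin E$ let $v(x)=-P(x)/G(x)$. By a gap we mean any component of $\mathbb R\setminus E$.

\begin{definition}\label{regions}
Fix $C>0$ and let $\xi=n/t$. For an endpoint $E_*$ of a gap $I$, let $\xi_*$ be the limit of $v(x)$ as $x\to E_*$ in $I$. Let $\lambda_m$ be the eigenvalues of $J$ outside $E$, and $v_m=v(\lambda_m)$.
\begin{itemize}
\item Transition regions $\T{I}$ and $\T{II}$: $|\xi-\xi_*|t^{2/3}\le C$, where $E_*$ is the right, respectively the left, endpoint of $I$.
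\item Modulation region $\T{III}$: $z_0(\xi)\in E$.
\item Fast-decaying region $\T{IV}$: $z_0(\xi)\notin\sigma(J)$.
\item Soliton regions $\T{S}$: $|n-v_mt|\le C$.
\end{itemize}
\end{definition}

Let $J_\pm$ be the restrictions of $J$ to $\pm n\ge1$, and let $m_\pm(z)$ be the diagonal entry of $(z-J_\pm)^{-1}$ at the site $\pm1$. The bounded gaps are denoted by $I_j=(E_j^-,E_j^+)$.

\begin{assumption}\label{assum}
We always assume \textup{(i)}. The other two conditions are used only where stated.
\begin{enumerate}
\item[(i)] $J$ is in the Szeg\H{o} class: its essential spectrum is $E$, the sum of $G$ over the eigenvalues of $J$, $J_+$ and $J_-$ is finite, and $\int\log|\Im m_\pm|\,d\omega_\infty>-\infty$.
\item[(ii)] $J$ differs from some $J(\alpha)$ in finitely many entries.
\item[(iii)] The edge $E_*$ satisfies the Akhiezer--Levin condition
\begin{equation}\label{AL}
\sum_{I_j\ne I}\frac{|I_j|}{\dist(E_*,I_j)}<\infty,
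\end{equation}
and the transmission coefficient \eqref{Tdef} obeys $T(x)=O(|x-E_*|^{1/2})$ as $x\to E_*$ in $I$.
\end{enumerate}
\end{assumption}

Condition (ii) implies (i), by Proposition~\ref{jost}. Condition (i) allows infinitely many eigenvalues, embedded singular spectrum, and different backgrounds at $\pm\infty$. The bound on $T$ in (iii) is the usual generic condition that a Wronskian does not vanish at $E_*$. For the almost Mathieu operators above, \eqref{AL} holds at every edge. Indeed, the gaps are exponentially small in their label \cite{LYZZ}, while the Diophantine condition and the H\"older continuity of the density of states bound $\dist(E_*,I_j)$ from below by a power of the label.

\subsection{Main results}
Section~\ref{sec2} defines the normalized reproducing kernels $K^\beta$, the frequencies $\mu,\nu$, the background solutions $X_n(t;\alpha)$, and the point $\alpha$ attached to $J$. We add a constant to all $x_n$ so that \eqref{norm} holds. Under (ii) this just means that $x_n(0)=X_n(0;\alpha)$ for large positive $n$.

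Let $\delta(z;\xi)$ be the multivalued meromorphic function on $\Omega$ with $\delta(\infty;\xi)>0$ and
\begin{equation}\label{delta}
\log|\delta(z;\xi)|=\int_{\lambda<z_0(\xi)}\log|T(\lambda)|\,d\omega_z(\lambda)+\sum_{\lambda_m<z_0(\xi)}G(z,\lambda_m),
\end{equation}
and let $\chi(\xi)$ be its character. Set
\begin{equation}\label{mod}
\begin{aligned}
x_n^{(\mathrm{mod})}(t;\xi)&=X_n(t;\alpha+\chi(\xi))+2\log\delta(\infty;\xi),\\
\beta(\xi)&=\alpha+\chi(\xi)+n\mu+t\nu .
\end{aligned}
\end{equation}

\begin{theorem}\label{main}
Let $x_n(t)$ solve \eqref{toda} and satisfy Assumption~\ref{assum}\textup{(i)}. Let $t\to+\infty$.
\begin{itemize}
\item \textup{Leading term in $\T{I}$--$\T{IV}$.} If $|n-v_mt|\to\infty$ for each fixed $m$, with no other restriction on $n$, then
\begin{equation}\label{lead}
x_n(t)=x_n^{(\mathrm{mod})}(t;n/t)+o(1).
\end{equation}

\item \textup{Soliton region $\T{S}$.} For fixed $m$, uniformly in $|n-v_mt|\le C$,
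\begin{equation}\label{sol}
x_n(t)=x_n^{(\mathrm{mod})}(t;v_m)-\log\Bigl(1-\frac{\gamma|K^\beta(\lambda_m)|^2}{1+\gamma\|k^\beta_{\lambda_m}\|^2}\Bigr)+o(1).
\end{equation}
Here $\beta=\beta(v_m)$, $k^\beta_\lambda$ is the reproducing kernel at $\lambda$, and
\[
\gamma=\gamma_m|\delta(\lambda_m;v_m)|^{-2}e^{-2G(\lambda_m)(n-v_mt)},
\]
with the norming constant $\gamma_m$ of Proposition~\ref{jost}.

\item \textup{Fast-decaying region $\T{IV}$.} Assume \textup{(ii)}. For $\xi$ in a compact subset of $\T{IV}$ there is $c>0$ with
\begin{equation}\label{fast}
x_n(t)=x_n^{(\mathrm{mod})}(t;\xi)+O(e^{-ct}).
\end{equation}

\item \textup{Transition regions $\T{I}$ and $\T{II}$.} Assume \textup{(ii)} and \textup{(iii)}. Uniformly in $|\xi-\xi_*|t^{2/3}\le C$,
\begin{equation}\label{trans}
x_n(t)=x_n^{(\mathrm{mod})}(t;\xi_*)\mp\varrho\,|K^{\beta(\xi_*)}(E_*)|^2\,\Lambda(s)\,t^{-1/3}+o(t^{-1/3}),
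\end{equation}
where $s=\pm2\varrho(\xi-\xi_*)t^{2/3}$ and the upper signs belong to $\T{I}$. Here $\varrho=\theta^{(1)}(6\theta^{(3)})^{-1/3}$, with the finite positive limits, taken in $I$,
\[
\theta^{(1)}=\lim_{x\to E_*}\frac{G(x)}{|x-E_*|^{1/2}},\qquad
\theta^{(3)}=\lim_{x\to E_*}\frac{|\Phi(x;\xi_*)|}{|x-E_*|^{3/2}} .
\]
The factor $|K^{\beta(\xi_*)}(E_*)|^2$ is bounded and has mean $1$ in $n$. The profile is
\[
\Lambda(s)=q(s)+\int_s^\infty q(y)^2\,dy,
\]
where $q''=sq+2q^3$ and $q\sim\Ai$ at $+\infty$. The function $u=s/2-\Lambda'$ solves the Painlev\'e XXXIV equation
\begin{equation}\label{P34}
2uu''=(u')^2+4u^3-2su^2-\tfrac14 .
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
Every sequence $(n,t)$ with $t\to\infty$ has a subsequence covered by \eqref{lead} or \eqref{sol}, so the leading term is known on the whole lattice. If $E$ has finitely many gaps, every $\ell^1$ perturbation satisfies \textup{(i)} by \cite{FrS}. Hence, even in finite genus, \eqref{lead} removes the moment condition and the excluded directions from the leading-order theorem of \cite{KT}. We do not claim a rate in $\T{III}$ outside the transition regions.
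\end{remark}

\begin{remark}
We take from \cite{FLYZ,FLY} the division into regions by collisions of the saddle point with branch points, and the treatment of a collision. There $\delta$ is frozen at the branch point, and what remains is a problem on the scale $t^{-2/3}$ with a cubic phase and a unimodular reflection coefficient. In our setting every neighborhood of $z_0$ may contain infinitely many gaps and eigenvalues, so the usual local parametrices are not available. We replace them by a weak limit of the Riemann--Hilbert (RH) problem for the leading term, and by a scaling limit of the reproducing kernel for the correction. The Hardy space form of the scattering relations comes from \cite{VoY,PY}.
\end{remark}

Section~\ref{sec2} sets up the RH problem and analyzes the phase. Sections~\ref{sec3} and~\ref{sec4} deal with the transition regions and Section~\ref{sec5} with the others. Section~\ref{sec6} completes the proof, and the Appendix solves the local model.

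\subsection{Notation}
Boundary values are taken on both banks of $E$, and $\omega=\omega_\infty$ is regarded as a measure on the two banks. Norms and inner products without a subscript are those of $L^2(\omega)$. The Wronskian is $[u,\tilde u]=a_n(u_n\tilde u_{n+1}-u_{n+1}\tilde u_n)$, and $\mathcal R_{nn}(z)$ are the diagonal entries of $(z-J(t))^{-1}$.

\section{Almost periodic solutions and a RH problem}\label{sec2}

\subsection{The almost periodic solution}
Let $h$ be meromorphic in $\overline{\mathbb C}\setminus[\min E,\max E]$. It has \emph{character} $\alpha\in\prod_j\mathbb R/\mathbb Z$ if it continues across each $I_j$ with $h(x+i0)=e^{2\pi i\alpha_j}h(x-i0)$. It is \emph{symmetric} if $h(\bar z)=\overline{h(z)}$. The terms Smirnov class, outer function, Blaschke product and singular factor refer to the lift of $h$ to the universal covering disk of $\Omega$. The Hardy space $H^2(\alpha)$ consists of the Smirnov functions of character $\alpha$ with boundary values in $L^2(\omega)$. For such $h$, the function $|h|^2$ has a harmonic majorant equal to $\|h\|^2$ at $\infty$.

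Let $g$ and $p$ be the analytic functions with real parts $G$ and $P$ that are real to the right of $E$. At infinity,
\[
g=\log(z/\operatorname{cap}E)+O(z^{-1}),\qquad p=z-\lambda_E+O(z^{-1}),\qquad\lambda_E=\int\lambda\,d\omega .
\]
We write $\mu$ and $t\nu$ for the characters of $e^{g}$ and $e^{tp}$. We shall often meet the products
\begin{equation}\label{prod}
H(z)=\frac1{\sqrt{(z-\min E)(z-\max E)}}\prod_j\frac{z-y_j}{\sqrt{(z-E_j^-)(z-E_j^+)}},\qquad y_j\in\overline{I_j}.
\end{equation}
Each of them equals $\int(z-\lambda)^{-1}d\sigma(\lambda)$ for a probability measure $\sigma$ on $E$.

The following facts on homogeneous sets are taken from \cite{SY}; see also \cite{PY,VoY}.
\begin{enumerate}
\item[(H1)] $\Omega$ is regular for the Dirichlet problem. The function $g'$ has the form \eqref{prod}, with zeros $c_j\in I_j$ such that $\sum G(c_j)<\infty$. It is imaginary a.e.\ on $E$, and $d\omega=|g'|\,d\lambda/2\pi$ on each bank. We denote by $W$ the Blaschke product with zeros $c_j$ and $W(\infty)>0$.

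\item[(H2)] Let $h$ be symmetric, single-valued and meromorphic in $\Omega$, with $\Im h$ of one sign in $\mathbb C^+$. If the sum of $G$ over its finite poles converges, then $h$ is an outer function times a quotient of Blaschke products.

\item[(H3)] (Direct Cauchy theorem.) If $h$ is single-valued, of Smirnov class, zero at $\infty$, and has Lebesgue integrable boundary values, then
\[
h(z)=\frac1{2\pi i}\int_E\frac{h(\lambda+i0)-h(\lambda-i0)}{\lambda-z}\,d\lambda .
\]

\item[(H4)] Let $k_\lambda^\alpha$ be the reproducing kernel of $H^2(\alpha)$, let $K^\alpha=k^\alpha_\infty/\|k^\alpha_\infty\|$, and define $\alpha^*$ so that $\alpha+\alpha^*$ is the character of $W$. Then $K^\alpha$ is symmetric, $K^\alpha(\infty)$ is positive and continuous in $\alpha$, and $K^\alpha(\infty)K^{\alpha^*}(\infty)=W(\infty)$. The functions
\[
\varphi_n=e^{-ng}K^{\alpha+n\mu},\qquad\varphi_n^*=e^{ng}K^{\alpha^*-n\mu}
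\]
solve $J(\alpha)u=zu$, with $\varphi_n^*=W\overline{\varphi_n}$ on $E$ and $[\varphi,\varphi^*]=W/g'$. The family $\{\varphi_n\}_{n\ge0}$ is an orthonormal basis of $H^2(\alpha)$. The diagonal resolvent entry $g'K^\alpha K^{\alpha^*}/W$ of $J(\alpha)$ has the form \eqref{prod}.
\end{enumerate}
By the last statement and (H2), $K^\alpha$ has no singular factor. The solution of \eqref{toda} with Lax operator $J(\alpha+t\nu)$ is \cite{ViY}
\begin{equation}\label{X}
X_n(t;\alpha)=-2n\log(2\operatorname{cap}E)-2\lambda_Et-2\log K^{\alpha+n\mu+t\nu}(\infty).
\end{equation}

\subsection{The Jost functions}
The Lax pair of \eqref{toda} is
\begin{equation}\label{lax}
J(t)\psi=z\psi,\qquad\dot\psi(n)=a_n\psi(n+1)-a_{n-1}\psi(n-1).
\end{equation}
Its fundamental matrix is entire and symmetric in $z$. Wronskians of solutions do not depend on $n$ and $t$, and square summability at $\pm\infty$ persists in time \cite[Ch.~12]{Te}.

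Put $a_+=a_0(0)$ and $a_-=a_{-1}(0)$. Let $D_\pm$ be the Blaschke product over the eigenvalues of $J_\pm$ in $\Omega$, multiplied by an outer function so that
\begin{equation}\label{D}
|D_\pm|^{-2}=2a_\pm^2\,|g'\Im m_\pm|\quad\text{on }E,\qquad D_\pm(\infty)>0 .
\end{equation}
Assumption~\ref{assum}(i) and (H2) make this possible. We let $\alpha$ be the character of $D_+$, and we translate the lattice so that
\begin{equation}\label{norm}
x_0(0)=-2\log D_+(\infty).
\end{equation}
The Jost functions $\psi_\pm(z,n,t)$ are the solutions of \eqref{lax} with
\[
\psi_\pm(z,0,0)=D_\pm,\qquad\psi_\pm(z,\pm1,0)=a_\pm m_\pm D_\pm .
\]
These two initial values are of Smirnov class by (H2) and have no common zero. For $z\notin E$ the solution $\psi_\pm$ is square summable at $\pm\infty$. The transmission coefficient is
\begin{equation}\label{Tdef}
T=\frac{W}{g'\,[\psi_+,\psi_-]},\qquad\text{so that}\qquad\mathcal R_{nn}=\frac{g'}{W}\,T\psi_+(n)\psi_-(n).
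\end{equation}

\begin{proposition}\label{jost}
\hfill
\begin{enumerate}
\item[(a)] $T$ is an outer function $T_0$ divided by the Blaschke product over the $\lambda_m$, and $T(\infty)>0$.
\item[(b)] A.e.\ on $E$ we have $T\psi_\mp=W\overline{\psi_\pm}+r_\pm\psi_\pm$, where $r_\pm$ do not depend on $n,t$ and $|T|^2+|r_\pm|^2=1$.
\item[(c)] The residue of $g'T\psi_-/W$ at $\lambda_m$ is $\gamma_m\overline{\psi_+(\lambda_m)}$, where $\gamma_m=\|\psi_+(\lambda_m,\cdot,0)\|_{\ell^2}^{-2}$.
\item[(d)] Assumption~\ref{assum}\textup{(ii)} implies \textup{(i)}, with the same $\alpha$. In that case there are solutions $\psi_\pm^*$ of \eqref{lax}, holomorphic in $\Omega\setminus\{\infty\}$, with $\psi^*_\pm=W\overline{\psi_\pm}$ on $E$. The $r_\pm$ continue to $\Omega\setminus\{\infty\}$ with poles only at the $\lambda_m$, and $T\psi_\mp=\psi_\pm^*+r_\pm\psi_\pm$ there.
\end{enumerate}
\end{proposition}

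\begin{proof}
(a) At $t=0$ we have $T=W\mathcal R_{00}/(g'D_+D_-)$, which has no singular factor by (H2). By \eqref{Tdef}, $T$ has no zeros, and its poles are the poles of the resolvent, which are simple.

(b) Formula \eqref{D} says that $[\psi_+,\overline{\psi_+}]=[\overline{\psi_-},\psi_-]=1/g'$. Thus $T\psi_\mp-W\overline{\psi_\pm}$ has zero Wronskian with $\psi_\pm$, which defines $r_\pm$. The Wronskian of $T\psi_\mp$ with its conjugate then gives $|T|^2=1-|r_\pm|^2$.

(c) For $j\ge n$ the $(j,n)$ entry of the resolvent is $g'T\psi_+(j)\psi_-(n)/W$, and the residue of the resolvent is the eigenprojection.

(d) Under (ii), $J$ and each of its half-line restrictions have a bounded number of eigenvalues per gap. Since $G\le G(c_j)$ on $I_j$, the sums in (i) converge. Let $\psi$ solve $J\psi=z\psi$ and equal $\varphi_n$ for $n\ge N$, with $N$ large. Each ratio $\psi(j+1)/\psi(j)$ is a multiple of a half-line Weyl function. By (H2), $\psi(0)$ is therefore an outer function times the Blaschke product over the eigenvalues of $J_+$. The identity $[\psi,\bar\psi]=[\varphi,\bar\varphi]=1/g'$ shows that $\psi(0)$ satisfies \eqref{D}. Hence the Szeg\H{o} integral converges and $\psi=\psi_+$. In the same way $\psi_-=\varphi^*$ near $-\infty$ at $t=0$.

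Let $\psi_+^*$ equal $\varphi^*$ near $+\infty$, and $\psi_-^*$ equal $\varphi$ near $-\infty$, at $t=0$. Then $[\psi_\pm,T\psi_\mp-\psi_\pm^*]=0$ in $\Omega\setminus\{\infty\}$, which gives the continuation of $r_\pm$.
\end{proof}

\subsection{Construction of the RH problem}
Put $\theta=ng+tp$, so that $\Re\theta=t\Phi(z;n/t)$ vanishes on $E$. Define $f_\pm=e^{\pm\theta}\psi_\pm(z,n,t)$.

\begin{RHP}\label{rhp}
\hfill
\begin{itemize}
\item $f_\pm$ are symmetric Smirnov functions, $f_+$ has character $\alpha+n\mu+t\nu$, and $Tf_+f_-/W$ is single-valued.
\item A.e.\ on $E$,
\begin{equation}\label{jump}
Tf_\mp=W\overline{f_\pm}+r_\pm e^{\mp2\theta}f_\pm .
\end{equation}
\item At each eigenvalue,
\begin{equation}\label{res}
\operatorname*{Res}_{\lambda_m}\frac{g'Tf_-}{W}=\gamma_me^{-2G(\lambda_m)(n-v_mt)}\,\overline{f_+(\lambda_m)} .
\end{equation}
\item $f_\pm(\infty)>0$ and $(Tf_+f_-)(\infty)=W(\infty)$.
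\end{itemize}
\end{RHP}

\begin{proposition}\label{apriori}
The pair $f_\pm$ solves RH problem~\ref{rhp}. Moreover,
\begin{gather}
x_n(t)=-2n\log(2\operatorname{cap}E)-2\lambda_Et-2\log f_+(\infty),\label{reco}\\
\|T_0f_+\|^2+\|T_0f_-\|^2\le2 .\label{bound}
\end{gather}
In particular, uniformly in $(n,t)$, the $f_\pm$ are bounded on compact subsets of $\Omega$ and the values $f_\pm(\infty)$ are bounded away from zero.
\end{proposition}

\begin{proof}
Near infinity, $\psi_+(n+1)/\psi_+(n)=a_n/z+O(z^{-2})$ is holomorphic. Then \eqref{lax} gives $\dot\psi_+(n)/\psi_+(n)=-z+b_n+O(z^{-1})$. With \eqref{norm} we obtain
\[
\psi_+=(2z)^{-n}e^{-tz}e^{-x_n(t)/2}\bigl(1+O(z^{-1})\bigr).
\]
So $f_+$ is holomorphic at $\infty$ and \eqref{reco} holds. Since the fundamental matrix is entire, $|f_+|\le C_{n,t}(1+|D_+|+|m_+D_+|)$, and $f_+$ is of Smirnov class. The same argument applies to $f_-$. The other conditions follow from Proposition~\ref{jost} and from $\mathcal R_{nn}/g'\to1$ at infinity.

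By Proposition~\ref{jost}(b), on $E$ we have
\[
|T\psi_+|^2+|T\psi_-|^2=2|\psi_+|^2+2\Re\frac{r_+\psi_+^2}W=2\Re\frac{T\psi_+\psi_-}W=\frac{2|\Im\mathcal R_{nn}|}{|g'|}.
\]
Now $|\Im\mathcal R_{nn}|/\pi$ is the density of the absolutely continuous part of a probability measure. Integration against $\omega$ gives \eqref{bound}.
\end{proof}

For a reference velocity $\xi_0$ we write $\delta=\delta(\cdot;\xi_0)$ and $\beta=\beta(\xi_0)$, and we set
\begin{equation}\label{F}
F_+=\delta f_+,\qquad F_-=\frac T\delta f_-,\qquad Z=\frac{K^\beta(\infty)}{F_+(\infty)} .
\end{equation}
The characters of $F_+$ and $F_-$ are $\beta$ and $\beta^*$. Our task in each region is to find the asymptotics of $Z$.

\subsection{Phase analysis}
\begin{lemma}\label{phase}
For each $\xi\in\mathbb R$ there is a unique $z_0=z_0(\xi)\in\mathbb R$ such that
\begin{equation}\label{sign}
\pm\Phi(z;\xi)>0\qquad\text{if}\quad|\Im z|<\pm(\Re z-z_0),\quad z\notin E .
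\end{equation}
The function $z_0$ is continuous and nonincreasing, $z_0(\pm\infty)=\mp\infty$, and $z_0(v(x))=x$ for real $x\notin E$. Furthermore,
\begin{equation}\label{factor}
p'(z)+\xi g'(z)=(z-y_0)H(z)
\end{equation}
with $H$ of the form \eqref{prod}. Either $y_0=z_0\in E$, or $y_0$ lies in a gap whose closure contains $z_0$.
\end{lemma}

\begin{proof}
Fill in all bounded gaps except the first $N$. For the resulting set, $p'+\xi g'$ is a real monic polynomial of degree $N+1$ divided by the square roots in \eqref{prod}. By Rolle's theorem it has a zero in every bounded gap, so its last zero $y_0$ is real. This gives \eqref{factor}, and the expansion at infinity gives $y_0=\int\lambda\,d\sigma-\xi$. By regularity, $G$ and $P$ for these sets converge to those of $E$ as $N\to\infty$. A diagonal subsequence of the zeros yields \eqref{factor} for $E$.

The function $H$ is strictly decreasing on each gap, positive to the right of $E$, and negative to the left of $E$. Also $\Phi=0$ on $E$. Hence $\Phi>0$ on the gaps to the right of $y_0$, and $\Phi<0$ on those to the left. If $y_0\in E$, put $z_0=y_0$.

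If $y_0\in I_j$, let $y^-\le y^+$ be the points $y_0,y_j$. On $I_j$ the function $\Phi$ decreases up to $y^-$, increases up to $y^+$, and then decreases. So there is $z_0\in[y^-,y^+]$ such that, on $I_j$, $\Phi$ is negative to the left of $z_0$ and positive to its right. Either of $y^\pm$ may serve as $y_0$ in \eqref{factor}. If $y_0$ lies in an unbounded gap, $\Phi$ changes sign there once, at a point $z_0$ farther from $E$ than $y_0$. This proves \eqref{sign} for real $z$.

Now let $0<\Im z<\Re z-z_0$. Suppose first that we can take $y_0\le z_0$. In the variable $w=(z-y_0)^2/2$ we have $\partial\Phi/\partial\Im w=-\Im H>0$. Therefore $\Phi(z)>\Phi(x)$, where
\[
x=y_0+\sqrt{2\Re w}\ge\Re z-\Im z>z_0,
\]
and so $\Phi(z)>0$. The only other case is $y_0<\min E$. Then
\[
\frac{\partial\Phi}{\partial\Im z}=\Im z\int\frac{\lambda-y_0}{|z-\lambda|^2}\,d\sigma>0,
\]
and $\Phi(z)>\Phi(\Re z)\ge0$. The left sector is symmetric.

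Two sectors that open towards each other overlap. Since $\Phi$ is continuous and increasing in $\xi$, this gives the uniqueness, monotonicity and continuity of $z_0$. The remaining claims follow from $\Phi(x;\xi)=G(x)(\xi-v(x))$.
\end{proof}

\section{Asymptotic analysis of transition region $\T{I}$}\label{sec3}

In this section Assumption~\ref{assum}(ii) and (iii) hold, $E_*$ is the right endpoint of $I$, and $\xi_0=\xi_*$. By Lemma~\ref{phase}, $v$ is decreasing, $\xi_*$ is finite and $z_0(\xi_*)=E_*$. Thus $\delta$ does not depend on $(n,t)$. Sections~\ref{lens} and~\ref{glob} do not use (iii), and they will be applied again in $\T{IV}$.

\subsection{Opening of the lenses}\label{lens}
Put $\varepsilon=(6\theta^{(3)}t)^{-1/3}$ and $x_R=E_*-\varepsilon^2$. Fix $x_L\in I$ such that $[x_L,E_*)$ contains no eigenvalue. For a large fixed $L$ define the triangles
\begin{align*}
\Omega_R&=\{\sqrt3\,|\Im z|<\Re z-x_R,\ \Re z<L\},\\
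\Omega_L&=\{\sqrt3\,|\Im z|<x_L-\Re z,\ \Re z>-L\}.
\end{align*}
Together they contain $\sigma(J)$. Their boundaries $\Sigma_R$ and $\Sigma_L$ are oriented counterclockwise.

The data in \eqref{delta} lie in $\Omega_L$. Harnack's inequality and the maximum principle therefore give
\begin{equation}\label{deltabound}
\bigl|\log|\delta|\bigr|\le CG
\end{equation}
in a fixed neighborhood of $\overline{\Omega_R}$. The same bound holds for $T/\delta$ near $\overline{\Omega_L}$. Set
\[
\rho=r_+e^{-2\theta}\delta^{-2},\qquad\tilde\rho=r_-e^{2\theta}(T/\delta)^{-2},
\]
and
\[
(M_1,M_2)=\begin{cases}(F_+,\ F_--\rho F_+),&z\in\Omega_R,\\(F_+-\tilde\rho F_-,\ F_-),&z\in\Omega_L,\\(F_+,\ F_-),&\text{elsewhere}.\end{cases}
\]
By Proposition~\ref{jost}(d), $M_2=e^{-\theta}\psi_+^*/\delta$ in $\Omega_R$ and $M_1=e^{\theta}\psi_-^*\delta/T$ in $\Omega_L$. Hence $M_1$ and $M_2$ have no poles, and
\begin{equation}\label{Mjump}
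M_2=W\overline{M_1}\quad\text{on }E .
\end{equation}

\subsection{Global parametrix}\label{glob}
Let $\varphi_j,\varphi_j^*$ now be the functions of (H4) for the character $\beta$, and let $A$ be the entry $a_{-1}$ of $J(\beta)$. The global parametrix is the matrix with rows $(\varphi_0,\varphi_0^*)$ and $(\varphi_{-1},\varphi_{-1}^*)$. Summation by parts gives the Christoffel--Darboux formula
\begin{equation}\label{CD}
k(w,z):=\sum_{j\ge0}\varphi_j(w)\varphi_j(z)=A\,\frac{\varphi_{-1}(z)\varphi_0(w)-\varphi_0(z)\varphi_{-1}(w)}{z-w}.
\end{equation}

\begin{proposition}\label{inteq}
For $w\in\Sigma_R$,
\begin{equation}\label{IE}
F_+(w)+\frac1{2\pi i}\int_{\Sigma_R}k(w,z)\,\frac{\rho F_+g'}{W}(z)\,dz=ZK^\beta(w)+O\bigl(e^{-ct}(|\varphi_0(w)|+|\varphi_{-1}(w)|)\bigr).
\end{equation}
Moreover,
\begin{equation}\label{ZI}
Z-Z^{-1}=\frac1{2\pi i}\int_{\Sigma_R}\frac{\rho F_+K^\beta g'}W\,dz+O(e^{-ct}).
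\end{equation}
\end{proposition}

\begin{proof}
Write $(M_1,M_2)=\mathcal E_1(\varphi_0,\varphi_0^*)+\mathcal E_2(\varphi_{-1},\varphi_{-1}^*)$. By (H4),
\[
\mathcal E_1=\frac{Ag'}W(M_2\varphi_{-1}-M_1\varphi_{-1}^*),\qquad
\mathcal E_2=\frac{Ag'}W(M_1\varphi_0^*-M_2\varphi_0).
\]
These functions are single-valued and symmetric, and $(\mathcal E_1,\mathcal E_2)(\infty)=(Z,0)$. By \eqref{Mjump}, and because $g'$ is imaginary on $E$, their boundary values on $E$ are real. So they agree on the two banks.

In each triangle, use Cauchy's formula to write $\mathcal E_i$ as the sum of a function holomorphic in the whole triangle and a function $h$ that is holomorphic off the enclosed part of $E$ and zero at $\infty$. For fixed $(n,t)$, the $|M_i|$ are bounded near $E$ by finite sums of moduli of $H^2$ functions, in view of \eqref{deltabound}. Also $g'/W$ is of Smirnov class by (H2). So $h$ satisfies the hypotheses of (H3), and $h=0$.

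Thus $\mathcal E$ jumps only on $\Sigma_L\cup\Sigma_R$, and it equals $(Z,0)$ plus the Cauchy integral of its jump. On $\Sigma_R$ the jump is $A\rho F_+(g'/W)(-\varphi_{-1},\varphi_0)$. On $\Sigma_L$ it is $O(e^{-ct})$, by \eqref{sign} and Proposition~\ref{apriori}. Substituting into $F_+=\mathcal E_1\varphi_0+\mathcal E_2\varphi_{-1}$ and using \eqref{CD} gives \eqref{IE}. The same identity at $w=\infty$, where $k(\infty,z)=K^\beta(\infty)K^\beta(z)$, gives \eqref{ZI}.
\end{proof}

\subsection{Local analysis at the edge}
The first step is to show that the gaps accumulating at $E_*$ become negligible. The argument is modeled on the estimates for homogeneous sets in \cite{Ca,JM}.

\begin{lemma}\label{green}
As $x\uparrow E_*$, we have $\sum_{I_j\ne I}\sup_{y\in I_j}G(x,y)\to0$.
\end{lemma}

\begin{proof}
In the variable $1/(y-x)$, the function $G(x,y)$ is a logarithmic potential plus a constant. It is therefore concave on the image of $I_j$, and its maximum there is at most twice its mean. By \eqref{AL}, this change of variable has uniformly bounded distortion on the $I_j\neq I$ when $x$ is near $E_*$. It thus suffices to estimate
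\[
U(z)=\sum\frac1{|I_j|}\int_{I_j}G(z,y)\,dy
\]
at $z=x$, uniformly over finite families of gaps $I_j\ne I$.

The function $U$ is continuous and vanishes on $E$. It attains its maximum $U_0$ at a point $y$ of some $I_j$ in the family. In the domain $(\mathbb C\setminus\mathbb R)\cup I_j$, it is the sum of a harmonic function and the Green potential of normalized length on $I_j$. By scaling, that potential is at most an absolute constant $C_0$. Let $d$ be the distance from $y$ to the nearer endpoint of $I_j$. On the adjacent interval of length $d$ outside $I_j$, the harmonic measure of this domain at $y$ has density at least $c/d$. By homogeneity, $E$ has harmonic measure at least $c\eta$. Hence $U_0\le C_0+(1-c\eta)U_0$, that is, $U_0\le C_0/(c\eta)$.

In $(\mathbb C\setminus\mathbb R)\cup I$ the function $U$ is harmonic. So $U(x)$ is at most $U_0$ times the harmonic measure at $x$ of the boundary outside $E$. The mass outside $[E_*,E_*+1]$ tends to zero. On that interval the density is at most
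\[
\frac{\sqrt{E_*-x}}{\pi(y-x)\sqrt{y-E_*}}\le\frac1{2\pi(y-E_*)} .
\]
The right side is integrable over $(E_*,E_*+1)\setminus E$ by \eqref{AL}, and dominated convergence applies.
\end{proof}

Fix a small $d_0>0$, and let
\[
\kappa=(E_*-z)^{1/2},\qquad S=\{z:\ 0<|z-E_*|\le d_0,\ |\arg(E_*-z)|\le5\pi/6\}.
\]
A symmetric function $h$ with a character has constant argument modulo $\pi$ on the upper side of $I$. We write $\hat h$ for its continuation from $\mathbb C^+$ through $I$, multiplied by a unimodular constant that makes it real on $I$. For $e^g$, $e^\theta$, $\delta$ and Blaschke products, we choose the sign that is positive near $E_*$. In particular $\hat g=G$ and $\hat\theta=t\Phi$ on $I$. For $F_+$ and the $\varphi_j$ we use one common constant $\upsilon$, and we put $\hat k=\upsilon^2k$ and $\hat\rho=\rho/(\upsilon^2W)$.

\begin{proposition}\label{edge}
As $z,w\to E_*$ in $S$, the following hold uniformly in $\beta$, $n$ and $t$.
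\begin{enumerate}
\item[(a)] $d\hat g/d\kappa=\theta^{(1)}+o(1)$, and
\[
\hat\theta=(n-\xi_*t)\,\theta^{(1)}\kappa\,(1+o(1))-t\,\theta^{(3)}\kappa^3(1+o(1)),
\]
where $0<\theta^{(1)},\theta^{(3)}<\infty$.
\item[(b)] $\hat K^\beta(z)$ tends to a bounded real limit $\hat K^\beta(E_*)$, and $K^\beta K^{\beta^*}/W\to|K^\beta(E_*)|^2$.
\item[(c)] $N^{-1}\sum_{j=0}^{N-1}|K^{\beta+j\mu}(E_*)|^2\to1$ as $N\to\infty$, and
\[
\hat k(w,z)=\frac{1+o(1)}{\theta^{(1)}(\kappa(w)+\kappa(z))}.
\]
\item[(d)] $\hat\rho=-e^{-2\hat\theta}(1+o(1))$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $z\in S$ and $I_j\ne I$ we have $\dist(z,I_j)\ge c\dist(E_*,I_j)$. By \eqref{AL}, the part of any product \eqref{prod} over $I_j\neq I$ therefore has a limit at $E_*$ that is bounded and bounded away from zero. The convergence is uniform in the $y_j$.

(a) This observation gives the claim for $g$, since no $c_j$ equals $E_*$. Next apply it to \eqref{factor} with $\xi=\xi_*$. We know that $\Phi(\cdot;\xi_*)<0$ on $I$. If $I$ is bounded, the monotonicity pattern in the proof of Lemma~\ref{phase} forces $y^+=E_*$ and $y^-\in I$. If $I$ is unbounded, it forces $y_0=E_*$. In both cases $(p'+\xi_*g')/\kappa$ has a positive limit. Now integrate from $E_*$.

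(b) By (H1) and (H4),
\[
Q_\beta:=\frac{K^\beta K^{\beta^*}}W=\prod_j\frac{z-y_j}{z-c_j}.
\]
Hence $Q_\beta$ converges uniformly to a bounded limit $Q_\beta(E_*)\ge0$. The functions $K^\beta$ and $K^{\beta^*}$ have equal moduli on $E$ and no singular factors. It follows that
\[
(\hat K^\beta)^2=\pm Q_\beta\hat W\prod_j\hat B_{y_j}^{\pm1},
\]
where $B_y$ is the Blaschke factor with zero $y$, and $B_y=1$ for $y\in E$.

Let $B$ be a Blaschke product with at most one zero in each $I_j\ne I$ and no other zeros. By Lemma~\ref{green}, $\hat B\to1$ along $I$, uniformly in the zeros. Since $\Re(1-\hat B)\ge0$, Harnack's inequality extends this to $S$.

It remains to treat the factor with $y\in I$. By the formula for the Green function and Jensen's inequality,
\[
|z-y|\,e^{G(z,y)}=\exp\Bigl(G(z)+\int\log|\lambda-y|\,d\omega_z\Bigr)\le|E_*-y|+o(1),
\]
uniformly in $y$. So $(z-y)\hat B_y^{\pm1}$ is small when $y$ is close to $E_*$, and $\hat B_y\to1$ uniformly when $y$ stays away from $E_*$. We conclude that $\hat W\to1$ and that $(\hat K^\beta)^2\to Q_\beta(E_*)$ uniformly. Since $S$ is connected, (b) follows.

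(c) Summation by parts gives
\[
(z-z')\sum_{j=0}^{N-1}\varphi_j(z)\varphi_j^*(z')=V_\beta(z,z')-e^{-N(g(z)-g(z'))}V_{\beta+N\mu}(z,z'),
\]
where $V_\beta(z,z')=A(\varphi_{-1}(z)\varphi_0^*(z')-\varphi_0(z)\varphi^*_{-1}(z'))$. This function is locally bounded, uniformly in $\beta$, and $V_\beta(z,z)=W/g'$. Differentiate in $z$ at $z=z'=x$, for fixed $x\in I$ near $E_*$. This yields
\[
\sum_{j=0}^{N-1}Q_{\beta+j\mu}(x)=N+O(1).
\]
Together with the uniform convergence in (b), it proves the first claim. For the second, write
\[
\hat k(w,z)=\sum_{j\ge0}e^{-jh}\hat K^{\beta+j\mu}(w)\hat K^{\beta+j\mu}(z),\qquad h=\hat g(w)+\hat g(z).
\]
By (a), $h\to0$ with $\Re h\ge c|h|$. Replacing the products by $|K^{\beta+j\mu}(E_*)|^2$ changes the sum by $o(1/|h|)$. Abel summation and the first claim then give $(1+o(1))/h$.

(d) Take $t=0$ in the Jost functions. They are polynomial combinations of the background solutions. By (b) they are bounded in $S$, and the local branch of $[\psi_+,\psi_-]$ has a limit at $E_*$. Since $|W/g'|\asymp|\kappa|$, Assumption~\ref{assum}(iii) says that this limit is nonzero. Hence $T\to0$ in $S$.

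By (c) we can pick a site $N$ to the right of the perturbation with $K^{\alpha+N\mu}(E_*)\ne0$. At that site,
\[
\frac{r_+\psi_+^2}W=\frac{T\psi_-\psi_+}W-Q_{\alpha+N\mu}\to-|K^{\alpha+N\mu}(E_*)|^2,\qquad\hat\psi_+^2\to|K^{\alpha+N\mu}(E_*)|^2 .
\]
Finally,
\[
\hat\rho=\frac{r_+\psi_+^2}{W\hat\psi_+^2}\,e^{-2\hat\theta}\,\hat\delta^{-2},
\]
and $\hat\delta\to1$ in $S$ by \eqref{deltabound} and the gradient estimate for harmonic functions.
\end{proof}

\subsection{Error estimate}
\begin{proposition}\label{ZT1}
Uniformly in $\T{I}$,
\[
2\log Z=-\varrho\,|K^\beta(E_*)|^2\Lambda(s)\,t^{-1/3}+o(t^{-1/3}).
\]
\end{proposition}

\begin{proof}
For large $t$, the set $\Sigma_R\setminus S$ stays in a compact subset of $\{\Phi(\cdot;\xi_*)>0\}$ that contains no eigenvalue. By Propositions~\ref{apriori} and~\ref{edge}(b), it contributes $O(e^{-ct})$ to \eqref{IE} and \eqref{ZI}.

On $\Sigma_R\cap S$ put $\kappa(z)=\varepsilon\zeta$ and $\kappa(w)=\varepsilon\zeta'$. Then $\zeta$ and $\zeta'$ run over the part $|\zeta|\le\sqrt{d_0}/\varepsilon$ of the contour $\mathcal C$ of the Appendix. We extend all functions and kernels by zero to the rest of $\mathcal C$. Since $\varepsilon\theta^{(1)}=\varrho t^{-1/3}$, Proposition~\ref{edge}(a) gives
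\[
-2\hat\theta=\zeta^3/3-s\zeta+o(1)
\]
locally uniformly in $\zeta$. If $d_0$ is small, it also gives $|e^{-2\hat\theta}|\le Ce^{-c|\zeta|^3}$. Equation \eqref{IE} becomes
\[
(1-\mathcal K^{(t)})\hat F_+=Z\hat K^\beta+O(e^{-ct})\qquad\text{in }L^\infty(\mathcal C).
\]
By Proposition~\ref{edge}, the kernel of $\mathcal K^{(t)}$ is bounded by $Ce^{-c|\zeta|^3}/(|\zeta|+|\zeta'|)$. Its difference from the kernel of the operator $\mathcal K_s$ in \eqref{Ks} tends to zero locally uniformly. Hence $\|\mathcal K^{(t)}-\mathcal K_s\|\to0$ on $L^\infty(\mathcal C)$. By Lemma~\ref{model}, the inverses $(1-\mathcal K^{(t)})^{-1}$ exist and are uniformly bounded for large $t$.

The number $Z$ is bounded above and below by Proposition~\ref{apriori}. By Proposition~\ref{edge}(b), $\mathcal K^{(t)}\hat K^\beta-\hat K^\beta(E_*)\mathcal K_s1\to0$ in $L^\infty(\mathcal C)$. Using $(1-\mathcal K)^{-1}=1+(1-\mathcal K)^{-1}\mathcal K$, we find that $\hat F_+$ is bounded and
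\[
\hat F_+-Z\hat K^\beta(E_*)\,(1-\mathcal K_s)^{-1}1\to0
\]
locally uniformly. Insert this into \eqref{ZI} and use \eqref{Lambda}. The result is
\[
Z-Z^{-1}=-\varepsilon\theta^{(1)}Z\bigl(|K^\beta(E_*)|^2\Lambda(s)+o(1)\bigr).
\]
Thus $Z=1+O(\varepsilon)$, and the claim follows.
\end{proof}

\section{Asymptotic analysis of transition region $\T{II}$}\label{sec4}

Let $E_*$ be the left endpoint of $I$, and again take $\xi_0=\xi_*$. The reflected lattice $\tilde x_n=-x_{-n}$ also solves \eqref{toda}, with $\tilde a_n=a_{-n-1}$ and $\tilde b_n=-b_{-n}$. It satisfies Assumption~\ref{assum} for the set $-E$, in which $-E_*$ is a right endpoint. From the definitions,
\[
\tilde f_\pm(z,-n,t)=f_\mp(-z,n,t),\qquad\tilde T(z)=T(-z),\qquad\tilde\delta(z)=(T/\delta)(-z).
\]
The velocities change sign, and $\varrho$ is unchanged. At the site $-n$, the roles of $F_+$ and $K^\beta$ are played by $F_-(-z)$ and $K^{\beta^*}(-z)$. Both $F_+F_-$ and $K^\beta K^{\beta^*}$ equal $W$ at infinity, so $\tilde Z=1/Z$. Also $|K^{\beta^*}(E_*)|=|K^\beta(E_*)|$, by Proposition~\ref{edge}(b) for the set $-E$. Proposition~\ref{ZT1} now gives
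\begin{equation}\label{ZT2}
2\log Z=\varrho\,|K^\beta(E_*)|^2\Lambda(s)\,t^{-1/3}+o(t^{-1/3}),\qquad s=-2\varrho(\xi-\xi_*)t^{2/3}.
\end{equation}

\section{Asymptotic analysis of the remaining regions}\label{sec5}

In Sections~\ref{modelRH}--\ref{solreg} only Assumption~\ref{assum}(i) is used. The $r_\pm$ are then merely bounded functions, so no lens can be opened. Instead, we use the signs \eqref{sign} to pass to a weak limit on $E$.

\subsection{The limiting RH problem}\label{modelRH}
\begin{lemma}\label{limit}
Let $\lambda\in\mathbb R\setminus E$ and $\gamma\ge0$. Suppose that $F_+\in H^2(\beta)$, that $F_-$ has character $\beta^*$, and that $B_\lambda F_-$ is of Smirnov class. Assume that
\[
F_-=W\overline{F_+}\ \text{ on }E,\qquad\operatorname*{Res}_\lambda\frac{g'F_-}W=\gamma\overline{F_+(\lambda)},\qquad(F_+F_-)(\infty)=W(\infty),
\]
and $F_+(\infty)>0$. Then
\[
F_+(\infty)^2=K^\beta(\infty)^2\Bigl(1-\frac{\gamma|K^\beta(\lambda)|^2}{1+\gamma\|k_\lambda^\beta\|^2}\Bigr).
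\]
\end{lemma}

\begin{proof}
For $h\in H^2(\beta)$, apply (H3) to $hF_-g'/W$ minus its principal part at $\lambda$. The coefficient of $1/z$ at infinity gives
\[
\langle h,F_+\rangle=\int\frac{hF_-}W\,d\omega=\frac{h(\infty)}{F_+(\infty)}-\gamma h(\lambda)\overline{F_+(\lambda)} .
\]
Hence $F_++\gamma F_+(\lambda)k^\beta_\lambda=K^\beta(\infty)K^\beta/F_+(\infty)$. Evaluate this at $\lambda$ and at $\infty$, and eliminate $F_+(\lambda)$.
\end{proof}

\subsection{Modulation region $\T{III}$ and the leading term}
Take any sequence $(n_k,t_k)$ with $t_k\to\infty$, and let $f_{\pm,k}$ and $\theta_k$ be the corresponding functions. After passing to a subsequence, $\xi_k=n_k/t_k$ converges in $[-\infty,\infty]$, and so $z_0(\xi_k)\to z_\infty\in[-\infty,\infty]$. By compactness and \eqref{bound}, we may also assume that the characters converge and that $f_{\pm,k}\to f_\pm$ locally uniformly. The limits $T_0f_\pm$ lie in Hardy spaces, and the last condition of RH problem~\ref{rhp} persists.

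\begin{lemma}\label{weak}
$Tf_-=W\overline{f_+}$ a.e.\ on $E\cap(z_\infty,\infty)$, and $Tf_+=W\overline{f_-}$ a.e.\ on $E\cap(-\infty,z_\infty)$.
\end{lemma}

\begin{proof}
We prove the first identity on the upper bank; the other cases are symmetric. Put $h_{\pm,k}=T_0f_{\pm,k}$. Then \eqref{jump} reads
\begin{equation}\label{hk}
Th_{-,k}=W\,\frac{T_0}{\overline{T_0}}\,\overline{h_{+,k}}+r_+e^{-2\theta_k}h_{+,k}.
\end{equation}
The coefficients $T$, $WT_0/\overline{T_0}$ and $r_+$ are bounded and independent of $k$.

By \eqref{bound} and Harnack's inequality, the $|h_{\pm,k}|^2$ have locally uniformly bounded harmonic majorants in $\Omega$. So the $h_{\pm,k}$ are bounded in the conformally invariant Hardy space of any simply connected subdomain of $\mathbb C^+$. In such a space, bounded and locally uniform convergence implies weak convergence of the boundary values with respect to harmonic measure. Taking $\mathbb C^+$ itself, we get $h_{\pm,k}\to T_0f_\pm$ weakly in $L^2(E,d\lambda)$.

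Now let $x>z_\infty$, and consider the triangle $\{0<\Im z<\Re z-x,\ \Re z<L\}$ with $L$ large. By Lemma~\ref{phase}, for large $k$ we have $|e^{-2\theta_k}|\le1$ there, and $e^{-2\theta_k}\to0$ locally uniformly. The same principle shows that $e^{-2\theta_k}h_{+,k}\to0$ weakly in $L^2$ of each compact subinterval of the base. Pass to the limit in \eqref{hk}, and then let $x\downarrow z_\infty$.
\end{proof}

\begin{proposition}\label{ZT3}
If $t\to\infty$ and $|n-v_mt|\to\infty$ for each $m$, then $Z\to1$ for $\xi_0=n/t$.
\end{proposition}

\begin{proof}
It suffices to consider a subsequence as above along which every $n_k-v_mt_k$ tends to $+\infty$ or to $-\infty$. By \eqref{res} and Proposition~\ref{apriori}, $f_-(\lambda_m)=0$ in the first case and $f_+(\lambda_m)=0$ in the second. The second case occurs exactly when $\lambda_m<z_0(\xi_k)$ for large $k$.

By dominated convergence in \eqref{delta}, the functions $\delta(\cdot;\xi_k)$ and their characters converge. Call the limit $\delta$. Its poles are cancelled by zeros of $f_+$, and the poles of $T/\delta$ are cancelled by zeros of $f_-$. Hence $F_+=\delta f_+$ and $F_-=(T/\delta)f_-$ are of Smirnov class. Their characters are $\beta$ and $\beta^*$, where $\beta=\lim\beta(\xi_k)$.

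On $E\cap(z_\infty,\infty)$ we have $|\delta|=1$. There Lemma~\ref{weak} gives $F_-=W\overline{F_+}$ and $|F_\pm|=|Tf_-|$. On $E\cap(-\infty,z_\infty)$ we have $|T/\delta|=1$. There the lemma gives the same relation, with $|F_\pm|=|Tf_+|$. Thus $F_\pm\in L^2(\omega)$. Lemma~\ref{limit} with $\gamma=0$ yields $F_+(\infty)=K^\beta(\infty)$. Since $K^\beta(\infty)$ is continuous in $\beta$, we obtain $Z\to1$.
\end{proof}

\subsection{Soliton region $\T{S}$}\label{solreg}
Let $\xi_0=v_m$, and take a subsequence as above along which $n_k-v_mt_k$ converges. Then $z_\infty=\lambda_m$. Because $v$ is strictly decreasing, \eqref{res} shows that $f_+$ vanishes at the eigenvalues below $\lambda_m$ and $f_-$ at those above it.

The preceding proof now applies with $\delta=\delta(\cdot;v_m)$. The only change is that $F_-$ may have a simple pole at $\lambda_m$. Dividing \eqref{res} by $\delta(\lambda_m)$ gives the residue condition of Lemma~\ref{limit}, with $\gamma$ as in Theorem~\ref{main}. Every sequence in $\T{S}$ has such a subsequence. Hence, uniformly in $\T{S}$,
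\begin{equation}\label{ZS}
Z^{-2}=1-\frac{\gamma|K^\beta(\lambda_m)|^2}{1+\gamma\|k^\beta_{\lambda_m}\|^2}+o(1).
\end{equation}
Here we used that the right side is continuous in $\beta$. Indeed, if $\beta_k\to\beta$, every locally uniform limit of the $K^{\beta_k}$ lies in the unit ball of $H^2(\beta)$ and has the extremal value $K^\beta(\infty)$, so it equals $K^\beta$. Moreover,
\[
\|k^\beta_\lambda\|^2=\sum_{j\ge0}e^{-2jG(\lambda)}|K^{\beta+j\mu}(\lambda)|^2 .
\]
This formula also shows that the main term in \eqref{ZS} is bounded away from zero.

\subsection{Fast-decaying region $\T{IV}$}
Assume (ii), and fix $\xi_0\in\T{IV}$. Choose fixed points $x_L<z_0(\xi_0)<x_R$ with $[x_L,x_R]\cap\sigma(J)=\emptyset$, and repeat Sections~\ref{lens} and~\ref{glob}. For $\xi$ near $\xi_0$ we have $\delta(\cdot;\xi)=\delta(\cdot;\xi_0)$. By \eqref{sign}, $\Phi\le-c$ on $\Sigma_L$ and $\Phi\ge c$ on $\Sigma_R$. Proposition~\ref{apriori} then shows that the integral in \eqref{ZI} is exponentially small, and so
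\begin{equation}\label{ZT4}
Z=1+O(e^{-ct}).
\end{equation}
A finite covering makes this uniform on compact subsets of $\T{IV}$.

\section{Proof of Theorem \ref{main}}\label{sec6}

Combining \eqref{mod}, \eqref{X}, \eqref{reco} and \eqref{F}, we have for every reference velocity $\xi_0$ the exact identity
\[
x_n(t)-x_n^{(\mathrm{mod})}(t;\xi_0)=2\log\frac{K^\beta(\infty)}{\delta(\infty)f_+(\infty)}=2\log Z .
\]
With $\xi_0=n/t$, Proposition~\ref{ZT3} gives \eqref{lead}, and \eqref{ZT4} gives \eqref{fast}. With $\xi_0=v_m$, formula \eqref{ZS} gives \eqref{sol}. With $\xi_0=\xi_*$, Proposition~\ref{ZT1} and \eqref{ZT2} give \eqref{trans}. The statements on $\theta^{(1)}$, $\theta^{(3)}$ and $|K^\beta(E_*)|^2$ are contained in Proposition~\ref{edge}, and \eqref{P34} is verified below. \qed

\appendix
\section{The Painlev\'e XXXIV model}

Let $\mathcal C=\{\zeta:\Re\zeta>0,\ \zeta^2=1-\tau e^{\pm i\pi/6},\ \tau\ge0\}$, oriented upwards. It goes to infinity in the directions $\pm5\pi/12$, so it is an Airy contour:
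\[
\frac1{2\pi i}\int_{\mathcal C}e^{\zeta^3/3-s\zeta}\,d\zeta=\Ai(s).
\]
On $L^\infty(\mathcal C)$ define
\begin{equation}\label{Ks}
(\mathcal K_sh)(\zeta')=\frac1{2\pi i}\int_{\mathcal C}\frac{e^{\zeta^3/3-s\zeta}h(\zeta)}{\zeta+\zeta'}\,d\zeta .
\end{equation}

\begin{lemma}\label{model}
For real $s$ the operator $1-\mathcal K_s$ is invertible, with inverse bounded locally uniformly in $s$. If $h=(1-\mathcal K_s)^{-1}1$, then
\begin{equation}\label{Lambda}
\frac1{2\pi i}\int_{\mathcal C}e^{\zeta^3/3-s\zeta}h(\zeta)\,d\zeta=\Lambda(s).
\end{equation}
\end{lemma}

\begin{proof}
The operator $\mathcal K_s$ is compact and depends continuously on $s$. Suppose that $h-\mathcal K_sh$ is a constant $h_0$, and put
\[
\phi(y)=\frac1{2\pi i}\int_{\mathcal C}e^{\zeta^3/3-(s+y)\zeta}h(\zeta)\,d\zeta\in L^2(0,\infty).
\]
Then $h(\zeta)=h_0+\int_0^\infty e^{-\zeta y}\phi(y)\,dy$. Substituting this back gives
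\[
(1-\mathsf A_s)\phi=h_0\Ai(s+\cdot),
\]
where $\mathsf A_s$ has the kernel $\Ai(s+y+y')$ on $L^2(0,\infty)$. By Ferrari and Spohn \cite{FeS}, its determinant is the GOE distribution of Tracy and Widom \cite{TW}:
\[
\det(1-\mathsf A_s)=\exp\Bigl(-\frac12\int_s^\infty\bigl(q(y)+(y-s)q(y)^2\bigr)dy\Bigr)>0 .
\]
So $h_0=0$ implies $\phi=0$ and $h=0$. The Fredholm alternative gives invertibility.

For $h_0=1$, the left side of \eqref{Lambda} is $\phi(0)$, which is the resolvent kernel of $\mathsf A_s$ at $(0,0)$. The operator $\mathsf A_s$ is unitarily equivalent to the one with kernel $\Ai(y+y')$ on $L^2(s/2,\infty)$. Differentiating the determinant with respect to the endpoint gives
\[
\phi(0)=2\frac d{ds}\log\det(1-\mathsf A_s)=\Lambda(s).\qedhere
\]
\end{proof}

Finally, $u=s/2-\Lambda'=q^2-q'+s/2$ satisfies $u'=\frac12-2qu$ and $u''=2q^2u-su+2u^2-q$. Eliminating $q$ gives \eqref{P34}. Up to scaling, this is the equation found in \cite{FLY}.

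\end{document}
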